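\documentclass[a4paper,11pt]{amsart}
\usepackage[hmargin=3cm,top=3cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{notations}{Notations}
\numberwithin{equation}{section}

\title[Strong convergence for polytropic fluids]{Strong convergence for expanding polytropic fluids and large-data modified scattering for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

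\begin{document}

\begin{abstract}
Carles, Carrapatoso and Hillairet proved that the rescaled density of a polytropic fluid on $\R^d$ converges weakly in large time. We show that, for weak solutions obeying the energy inequality, the convergence is strong in $L^1$, with an algebraic rate. This holds for the Euler equations if $\gamma<1+2/d$, for the Euler--Korteweg system for all $\gamma>1$, and for the degenerate (quantum) Navier--Stokes equations if $\gamma<1+1/d$. Without viscosity, and for $\gamma\le1+1/(2d)$, we find the exact order of convergence in Wasserstein distance. As a consequence, every solution of the defocusing nonlinear Schr\"odinger equation with data in $\Sigma$ has modified scattering in $L^2$, in any dimension, for the critical long range power and for an interval of powers below it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the long-time shape of a finite mass of gas released in $\R^d$, $d\ge1$. The density $\rho\ge0$ and the velocity $u$ obey
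\begin{align}
&\partial_t\rho+\Div(\rho u)=0,\label{f1}\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla\rho^\gamma=\Div\Big(\frac{\eps^2}{2}\mathbb K[\rho]+\nu\sqrt\rho\,\mathbb S\Big),\label{f2}
\end{align}
where $\gamma>1$, $\eps\ge0$, $\nu\ge0$, and
\[
\tfrac12\mathbb K[\rho]=\tfrac14\nabla^2\rho-\nabla\sqrt\rho\otimes\nabla\sqrt\rho,\qquad \mathbb S=\tfrac12\sqrt\rho\,(\nabla u+\nabla u^\top).
\]
Four models are included:
\begin{itemize}
\item the Euler equations, for $\eps=\nu=0$;
\item the Euler--Korteweg system, for $\eps>0=\nu$;
\item the Navier--Stokes equations with degenerate viscosity, for $\nu>0=\eps$;
\item their quantum version, for $\eps>0$ and $\nu>0$.
\end{itemize}
Throughout, we set
\[
\sigma=\gamma-1,\qquad \alpha=d(\gamma-1).
\]

\subsection{Main results}
The mass $M=\int\rho$ is conserved. The energy is
\[
E=\frac12\int_{\R^d}\big(\rho|u|^2+\eps^2|\nabla\sqrt\rho|^2\big)\dd x+\UU(\rho),\qquad\text{where}\quad \UU(\rho)=\frac1\sigma\int\rho^\gamma .
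\]
The gas is expected to spread linearly in time, so we introduce
\[
R(t,y)=t^d\rho(t,ty),\qquad K(t)=\frac{t^{\alpha-2}}2\int_{\R^d}\big(\rho|x-tu|^2+\eps^2t^2|\nabla\sqrt\rho|^2\big)\dd x .
\]
The classical dispersive estimate \cite{GV,Se97} says that $F=K+\UU(R)$ stays bounded when $\nu=0$ and $\alpha\le2$. This gives weak compactness for $R$. It does not prevent $R$ from oscillating on finer and finer scales, and our purpose is to exclude such oscillations.

\begin{notations}
A \emph{density} is a nonnegative integrable function with mass $M$ and finite second moment. We write $W_2$ for the quadratic Wasserstein distance between measures of mass $M$, and $T_\#\mu$ for the image of $\mu$ under $T$. The norm of $L^p(\R^d)$ is $\|\cdot\|_p$, and $\Gamma_\kappa$ is the centered Gaussian kernel with covariance $\kappa^2I$. Constants $C$ may depend on the solution, but not on time.
\end{notations}

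\subsubsection{Rigidity result}
We consider weak solutions $(\sqrt\rho,\sqrt\rho u)$, with $\rho\not\equiv0$, in the following sense.
\begin{itemize}
\item[(A1)] The functions $(1+|x|)\sqrt\rho$, $\rho^{\gamma/2}$, $\sqrt\rho u$ and $\eps\nabla\sqrt\rho$ belong to $L^\infty_{\rm loc}(0,\infty;L^2)$.
\item[(A2)] Equations \eqref{f1}--\eqref{f2} hold in $\mathcal D'((0,\infty)\times\R^d)$ for some symmetric tensor $\mathbb S\in L^2_{\rm loc}(0,\infty;L^2)$.
\item[(A3)] The energy inequality $\frac{\mathrm d}{\mathrm dt}E+\nu\|\mathbb S\|_2^2\le0$ holds in $\mathcal D'(0,\infty)$.
\end{itemize}
No relation between $\mathbb S$ and $\nabla u$ is needed. We always use the weakly continuous representative of $t\mapsto\rho(t)$.

The closest earlier result is the main theorem of Carles, Carrapatoso and Hillairet \cite{CCH}. It states that $R(t)$ converges weakly to a measure $R_\infty$, and the proof gives a rate in $W^{-4,p'}$, $p>d$. It also states that $R_\infty\in L^1$ in the three cases listed below, with the upper endpoints included. To our knowledge, strong convergence was available only for special families, such as the small smooth solutions of \cite{Se97,Gr} or solutions of short range Schr\"odinger equations \cite{TY}.

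\begin{theorem}\label{th:main}
Assume {\rm(A1)--(A3)} and one of the following:
\begin{itemize}
\item[(i)] $\eps=\nu=0$ and $1<\gamma<1+2/d$;
\item[(ii)] $\eps>0$, $\nu=0$ and $\gamma>1$;
\item[(iii)] $\eps\ge0$, $\nu>0$ and $1<\gamma<1+1/d$.
\end{itemize}
Then there are a density $R_\infty$ and constants $C,\delta>0$ such that
\begin{equation}\label{eq:L1}
\|R(t)-R_\infty\|_1\le Ct^{-\delta},\qquad\forall\,t\ge1 .
\end{equation}
In cases {\rm(i)} and {\rm(iii)}, and in case {\rm(ii)} when $\alpha<2$ and $\gamma\le2$, there is moreover $\beta>0$ such that, for a.e.\ $t\ge1$,
\begin{equation}\label{eq:rates}
K(t)+\big\|R(t)^{\gamma/2}-R_\infty^{\gamma/2}\big\|_2^2\le Ct^{-\beta},\qquad W_2(R(t),R_\infty)\le Ct^{-(\alpha+\beta)/2}.
\end{equation}
If $\nu=0$, one can take
\begin{equation}\label{eq:beta}
\beta=\min\Big(\alpha,\frac{2-\alpha}3\Big).
\end{equation}
\end{theorem}

\begin{remark}
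In \cite{CCH}, the place of (A3) is taken by a list of decay bounds, which are formally derived there from the energy balance. We need the energy inequality itself. It holds with equality for smooth decaying solutions and for all solutions coming from the Schr\"odinger equation. We do not address the existence of weak solutions satisfying (A3) when $\nu>0$. Also, \cite{CCH} rescales by a function $\tau(t)\sim t$. This does not affect convergence in $L^1$, on which dilations act continuously.
\end{remark}

\subsubsection{Optimality}
For $\nu=0$ and $\alpha\le1/2$, the Wasserstein rate in \eqref{eq:rates} is $t^{-\alpha}$, and no solution does better. For $\nu>0$, some restriction on $\gamma$ is necessary.

\begin{proposition}\label{prop:opt}
{\rm(a)} Assume {\rm(A1)--(A3)}, $\nu=0$ and $\alpha<1$. Then
\[
\liminf_{t\to\infty}t^\alpha W_2(R(t),R_\infty)>0 .
\]
{\rm(b)} Let $\eps=0$, $\nu>0$ and $\gamma=1+2/d$. There is a smooth solution satisfying {\rm(A1)--(A3)} for which $R(t)$ converges weakly to a Dirac mass.
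\end{proposition}

We do not know whether \eqref{eq:beta} is optimal for $\alpha>1/2$. Apart from (b), we leave open the question of strong convergence for the Euler equations with $\gamma\ge1+2/d$, and for the viscous models with $\gamma\ge1+1/d$.

\subsection{Nonlinear Schr\"odinger equation}
Consider the defocusing equation
\begin{equation}\label{nls}
i\partial_t\psi+\tfrac12\Delta\psi=|\psi|^{2\sigma}\psi,\qquad \psi_{|t=0}=\psi_0\in\Sigma:=\{f\in H^1(\R^d):\ xf\in L^2\}.
\end{equation}
Other positive coefficients are reached by scaling. For $0<\sigma<2/(d-2)_+$ there is a unique solution $\psi\in C(\R;\Sigma)$, with conserved mass and energy \cite{Caz}. Define $\Psi$ by
\[
\psi(t,x)=(it)^{-d/2}e^{i|x|^2/(2t)}\,\Psi(t,x/t).
\]
If $d\sigma>1$, then $\Psi(t)$ converges in $L^2$ \cite{TY}. If $d\sigma\le1$, the nonlinearity is long range and a phase correction is required.

For the critical power $d\sigma=1$, modified scattering is known for small data when $d\le3$ \cite{HN}. For large data it is known in the integrable case $d=1$ \cite{DZ}, and for a class of strongly oscillating data \cite{CN}. For general data and $d=2$, Georgiev and Ozawa \cite{GO} use a phase that depends on the whole solution. They obtain local $L^2$ convergence of the corrected profile, and $L^p$ convergence, $2<p<\infty$, in the radial case. The converse problem, in which the final state is prescribed, goes back to \cite{Oz}. See \cite{KM,SW1,SW2} for recent progress on it, and \cite{SW2} for a fuller history.

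\begin{theorem}\label{th:nls}
Let $d\ge1$, $0<\sigma<2/(d-2)_+$ and $\psi_0\in\Sigma$. Then $|\Psi(t)|^2$ converges in $L^1(\R^d)$ as $t\to\infty$, at an algebraic rate. If in addition
\[
\tfrac45<d\sigma\le1,
\]
then there is $\Psi_+\in L^2(\R^d)$ such that, with $S(t)=\int_1^ts^{-d\sigma}\dd s$,
\[
\big\|\Psi(t)-e^{-iS(t)|\Psi_+|^{2\sigma}}\Psi_+\big\|_2\le Ct^{-(5d\sigma-4)/12},\qquad\forall\,t\ge1 .
\]
\end{theorem}

For $d\sigma=1$ the phase is the usual one, $|\Psi_+|^{2/d}\ln t$, and the error is $O(t^{-1/12})$. There is no assumption of smallness, symmetry or pointwise decay. Without any weight on the data, modified scattering with a fixed profile can fail \cite{Ch}. The natural range for the above phase is $1/2<d\sigma\le1$ (see \cite{SW1}), and our argument does not reach $1/2<d\sigma\le4/5$.

\subsection{Outline of the paper}
Section~\ref{sec:main} proves Theorem~\ref{th:main}. The idea is to test the momentum equation with the optimal transport map that sends $R$ to one step of the scheme of Jordan, Kinderlehrer and Otto \cite{JKO}. With this choice the Korteweg term has a favorable sign, and the excess of internal energy is controlled by $K$.

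Several ingredients come from elsewhere. The second derivative of $W_2^2$ along Euler flows is used in \cite{CCT}, and the pressure inequality is McCann's displacement convexity \cite{Mc}. Differentiating the Monge--Amp\`ere equation to reach the Fisher information is an idea of Kolesnikov \cite{Ko}; see \cite{Co} for related computations on the scheme of \cite{JKO}. Our Lyapunov function is modeled on those for inertial gradient dynamics \cite{SBC,ACR}. The constrained transport problem used in the viscous case is a periodic variant of that of Gozlan and Juillet \cite{GJ}.

Section~\ref{sec:nls} proves Theorem~\ref{th:nls}, and Section~\ref{sec:opt} proves Proposition~\ref{prop:opt}. The appendices contain the energy computations and the construction of the step of \cite{JKO}.

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

From now on the time variable is $r=1/t$, and we write $R(r)$, $K(r)$, $F(r)$. Set $a(r)=r^{\alpha-2}$ and
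\[
\Lambda=t^{d/2}\big(x\sqrt\rho-t\sqrt\rho u\big),\qquad\mathbb V=-t^{2+d/2}\,\mathbb S,
\]
both evaluated at $x=ty$. Then
\begin{equation}\label{eq:K}
2aK=\|\Lambda\|_2^2+\eps^2\|\nabla\sqrt R\|_2^2 .
\end{equation}
In Appendix~\ref{app:energy} we check that
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_rR+\Div(\sqrt R\Lambda)=0,\\
&\partial_r(\sqrt R\Lambda)+\Div\Big(\Lambda\otimes\Lambda+aR^\gamma I-\frac{\eps^2}2\mathbb K[R]+\mathbb E\Big)=0,
\end{aligned}\right.
\end{equation}
with $\mathbb E=\nu\sqrt R\,\mathbb V$, and that, in the sense of distributions,
\begin{equation}\label{eq:mono}
rF'\ge(2-\alpha)K+\frac\nu2r^{3-\alpha}\|\mathbb V\|_2^2-\frac{\nu dM}2r^{1-\alpha}.
\end{equation}

Hence $F$ is bounded on $(0,1]$ if $\nu=0$ and $\alpha<2$, or if $\nu>0$ and $\alpha<1$. If $\nu=0$ and $\alpha\ge2$, then $aF$ is nondecreasing. In all cases of the theorem,
\begin{equation}\label{eq:crude}
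aK\le Cr^{\alpha'-2}\quad\text{on }(0,1],\qquad\alpha'=\min(\alpha,2).
\end{equation}
The continuity equation gives \cite[Theorem 8.3.1]{AGS}
\begin{equation}\label{eq:BB}
W_2(R(r_1),R(r_2))\le\Big|\int_{r_1}^{r_2}\sqrt{2aK}\dd r\Big| .
\end{equation}
So $R(r)$ has a limit $R_\infty$ in $W_2$ as $r\to0$. By lower semicontinuity, $\UU(R_\infty)\le\liminf_{r\to0}F$. In particular $R_\infty\in L^\gamma$ if $\alpha<2$.

We first settle case (ii) when $\alpha>1$. Let $r/2\le r'\le r\le1$. By \eqref{eq:K}, \eqref{eq:crude} and the continuity equation,
\[
\|R(r)-R(r)*\Gamma_\kappa\|_1\le C\kappa\, r^{\alpha'/2-1},\qquad\|(R(r)-R(r'))*\Gamma_\kappa\|_1\le C\kappa^{-1}r^{\alpha'/2}.
\]
With $\kappa=\sqrt r$ we get $\|R(r)-R(r')\|_1\le Cr^{(\alpha'-1)/2}$, and \eqref{eq:L1} follows by dyadic summation. Since $\gamma>2$ implies $\alpha>1$, it remains to treat the cases in which \eqref{eq:rates} is claimed. In all of them $\alpha<2$, which we assume from now on.

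\begin{proposition}\label{prop:key}
In these cases there is $\beta>0$, given by \eqref{eq:beta} if $\nu=0$, such that for a.e.\ $r\in(0,1/2)$ and every density $\mu$,
\begin{align}
W_2^2(R(r),R_\infty)&\le Cr^{\alpha+\beta},\label{ka}\\
F(r)&\le\UU(R_\infty)+Cr^\beta,\label{kb}\\
\UU(R_\infty)&\le\UU(\mu)+Cr^\beta+Cr^{-\alpha}W_2^2(\mu,R_\infty).\label{kc}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The choice $\mu=R(r)$ gives $K=F-\UU(R)\le Cr^\beta$. Next take $\mu=\frac12(R(r)+R_\infty)$. Since $W_2^2$ is convex in each argument,
\[
\tfrac12\UU(R(r))+\tfrac12\UU(R_\infty)-\UU(\mu)\le Cr^\beta .
\]
By homogeneity and strict convexity, there is $c_\gamma>0$ such that
\begin{equation}\label{eq:conv}
\frac{p^\gamma+q^\gamma}2-\Big(\frac{p+q}2\Big)^\gamma\ge c_\gamma\big(p^{\gamma/2}-q^{\gamma/2}\big)^2,\qquad p,q\ge0 .
\end{equation}
This proves \eqref{eq:rates}. By the Cauchy--Schwarz inequality,
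\begin{equation}\label{eq:pL1}
\|R-R_\infty\|_\gamma^\gamma\le\|R^\gamma-R_\infty^\gamma\|_1\le Cr^{\beta/2}.
\end{equation}
Second moments are bounded, so $\|R-R_\infty\|_1\le CN^{d(1-1/\gamma)}\|R-R_\infty\|_\gamma+CN^{-2}$ for all $N>0$. Optimizing in $N$ gives \eqref{eq:L1} for a.e.\ $t$, and then for all $t$ by lower semicontinuity.
\end{proof}

\begin{remark}
The profile cannot be arbitrarily rough. In \eqref{kc}, take $\mu=\frac12(R_\infty+R_\infty(\cdot+z))$ and $r\approx|z|^{2/(\alpha+\beta)}$. By \eqref{eq:conv},
\[
\|R_\infty^{\gamma/2}(\cdot+z)-R_\infty^{\gamma/2}\|_2\le C|z|^{\beta/(\alpha+\beta)} .
\]
\end{remark}

\subsection{A virial inequality}
Here $(R,\Lambda)$ is any solution of \eqref{sys} with the integrability of (A1) and with $\mathbb E\in L^1_{\rm loc}(0,\infty;L^1)$. The function $K$ is defined by \eqref{eq:K}.

We regularize and periodize. Let $\bar f$ be the convolution of $f$ with $\Gamma_h$ in $y$ and with a smooth probability kernel supported in $[-h,h]$ in $r$. For $L\ge1$, let $\T=\R^d/L\mathbb Z^d$, and put
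\[
f^\sharp=\sum_{n\in\mathbb Z^d}\bar f(r,y+Ln),\qquad\varrho=R^\sharp,\qquad v=(\sqrt R\Lambda)^\sharp/\varrho,\qquad V=-\ln\varrho .
\]
Then $\varrho$ is smooth and positive, $v$ is smooth, and $\partial_r\varrho+\Div(\varrho v)=0$. For periodic functions, $\UU$ and $W_2$ are computed on $\T$. We work on a compact interval of $(0,\infty)$, and we shall let $L\to\infty$ first and $h\to0$ afterwards.

Fix $r_0$, and let $X(r,y)\in\R^d$ be the flow of $v$ with $X(r_0,y)=y$. Let $\phi$ be a convex function such that $\phi-\frac12|y|^2$ is periodic and $T=\nabla\phi$ is Lipschitz. Set $g=\nabla^2\phi\ge0$ and
\[
\Phi(r)=\frac12\int_\T|X(r,y)-T(y)|^2\varrho(r_0,y)\dd y .
\]

\begin{lemma}\label{lem:virial}
Suppose that a density $\eta\in L^\gamma(\T)$ and a Borel set $Y\subset\T$ satisfy
\[
T_\#\big(\mathbf 1_Y\varrho(r_0)\big)\le\eta,\qquad\tr g\ge d+1/\sigma\quad\text{a.e.\ outside }Y .
\]
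Then, at $r=r_0$,
\[
\Phi''\le2\,\overline{aK}+a\big(\UU(\eta)-\UU(\bar R)\big)-\frac{\eps^2}4\int_\T\varrho\,g:\nabla^2V+\int_\T(I-g):\mathbb E^\sharp+o_h .
\]
Here $o_h$ is a continuous function of $r$, independent of $L$, $\phi$ and $\eta$, which tends to $0$ in $L^1_{\rm loc}$ as $h\to0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the tensor under the divergence in the second line of \eqref{sys}. Then $\varrho(\partial_rv+v\cdot\nabla v)=-\Div(\Pi^\sharp-\varrho v\otimes v)$. An integration by parts gives
\[
\Phi''(r_0)=\int_\T\varrho|v|^2+\int_\T(I-g):(\Pi^\sharp-\varrho v\otimes v).
\]
By the Cauchy--Schwarz inequality, in the sense of symmetric matrices,
\[
(\Lambda\otimes\Lambda)^\sharp\ge\varrho v\otimes v,\qquad-\tfrac12\mathbb K[R]^\sharp\ge\frac{\nabla\varrho\otimes\nabla\varrho}{4\varrho}-\frac14\nabla^2\varrho=\frac14\varrho\nabla^2V .
\]
Since $g\ge0$, the kinetic and Korteweg terms together contribute at most
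\[
2\,\overline{aK}-\frac{\eps^2}4\int_\T\varrho\,g:\nabla^2V .
\]

The pressure contributes $\int_{\R^d}\overline{aR^\gamma}\,(d-\tr g)$. Let $a_h=a(r+h)\le a$. Jensen's inequality gives $\overline{aR^\gamma}\ge a_h\bar R^\gamma$, so this contribution is at most
\[
d\int_{\R^d}\big(\overline{aR^\gamma}-a_h\bar R^\gamma\big)+a_h\int_{\R^d}\bar R^\gamma(d-\tr g).
\]
For compact $B\subset Y$, the area formula gives $\int_B\varrho\le\int_{T(B)}\eta\le\int_B\eta(T)\det g$. Thus $\bar R\le\varrho\le\eta(T)\det g$ a.e.\ on $Y$. We also have
\[
\sigma(\tr g-d)\ge\sigma\ln\det g\ge1-(\det g)^{-\sigma}.
\]
Therefore $\sigma\bar R^\gamma(d-\tr g)\le\mathbf 1_Y\bar R\,\eta(T)^\sigma-\bar R^\gamma$ on $Y$, and the same holds outside $Y$ by assumption. Integrating over $\R^d$,
\[
\int_{\R^d}\bar R^\gamma(d-\tr g)\le\frac1\sigma\int_Y\varrho\,\eta(T)^\sigma-\UU(\bar R)\le\UU(\eta)-\UU(\bar R).
\]
This proves the lemma with $o_h=d\int(\overline{aR^\gamma}-a_h\bar R^\gamma)+(a-a_h)\UU(\bar R)$.
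\end{proof}

We shall combine Lemma~\ref{lem:virial} with the classical concavity criterion of Schwarz, in the following form. Let $w$ and $B$ be continuous. If at each $r_0$ the function $w$ is touched from above by a $C^2$ function whose second derivative at $r_0$ is at most $B(r_0)$, then $w''\le B$ in $\mathcal D'$.

The next lemma provides a map $T$ for which the Korteweg term has a sign. Put $e_q(s)=s^{1+q}/q$ for $q>0$, and $e_0(s)=s\ln s$.

\begin{lemma}\label{lem:jko}
Let $\varrho=e^{-V}$ be a smooth positive density on $\T$, and let $q\ge0$, $\lambda>0$. The functional
\[
\zeta\mapsto\tfrac12W_2^2(\varrho,\zeta)+\lambda\int_\T e_q(\zeta)
\]
has a smooth positive minimizer $\eta$ among densities. The optimal map $T=\nabla\phi$ from $\varrho$ to $\eta$ is a smooth diffeomorphism, and
\begin{equation}\label{eq:EL}
T^{-1}=\mathrm{id}+\nabla k,\qquad k=\lambda e_q'(\eta),\qquad\eta\circ T\le\eta .
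\end{equation}
If $q\le1$, then $g=\nabla^2\phi$ satisfies
\begin{equation}\label{eq:sign}
\int_\T\varrho\,g:\nabla^2V\ge\frac3{(1+q)\lambda}\int_\T\varrho\,\eta(T)^{-q}\,|g-I|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Everything except \eqref{eq:sign} is standard, and is proved in Appendix~\ref{app:jko}. Let $Z=-\ln\eta$, and write $g^{ij}$ for the entries of $g^{-1}$. Below, $\eta$, $Z$ and the derivatives of $Z$ are evaluated at $T(y)$. Differentiating twice the Monge--Amp\`ere equation $V=Z(T)-\ln\det g$, we obtain
\[
\partial_{mn}V=(g\,\nabla^2Z\,g)_{mn}+\tr\big(g^{-1}\partial_mg\,g^{-1}\partial_ng\big)-\big(g^{ij}\partial_{ij}-\partial_iZ\,\partial_i\big)g_{mn}.
\]
We have $\varrho g^{-1}=\eta(T)\operatorname{cof}g$, and $\operatorname{cof}g$ is divergence free. So the operator in the last term equals $\varrho^{-1}\partial_i(\varrho g^{ij}\partial_j\,\cdot\,)$.

Multiply by $\varrho g_{mn}$, sum and integrate. The last term gives $\int\varrho g^{ij}\partial_ig:\partial_jg\ge0$. The middle term is the Gram matrix of the symmetric matrices $g^{-1/2}\partial_mg\,g^{-1/2}$, so its contribution is also nonnegative. Thus
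\[
\int_\T\varrho\,g:\nabla^2V\ge\int_\T\varrho\,\tr(g^3\nabla^2Z).
\]
By \eqref{eq:EL}, $g^{-1}-I=\nabla^2k(T)$. This reads
\[
\nabla^2Z=q\,\nabla Z\otimes\nabla Z+N,\qquad N=\frac{I-g^{-1}}{(1+q)\lambda\eta^q}.
\]
For $p>0$ we have $(p^3-1)(1-1/p)\ge3(p-1)^2$. Hence
\[
\tr(g^3\nabla^2Z)\ge\tr(g^3N)\ge\tr N+\frac{3|g-I|^2}{(1+q)\lambda\eta^q}.
\]
Finally, changing variables by $T$ and integrating by parts,
\[
\int_\T\varrho\tr N=\int_\T\eta\,\big(\Delta Z-q|\nabla Z|^2\big)=(1-q)\int_\T\eta|\nabla Z|^2\ge0 .\qedhere
\]
\end{proof}

\subsection{The inviscid case}
Assume $\nu=0$, and either $\eps=0$ or $\sigma\le1$. Let $c>0$ satisfy
\begin{equation}\label{eq:c}
c\,\alpha(1-\alpha)\le1 .
\end{equation}
Set $\lambda(r)=cr^\alpha$ and
\[
G(r)=\inf_{\zeta}\Big\{\UU(\zeta)+\frac{W_2^2(R(r),\zeta)}{2\lambda(r)}\Big\},\qquad P=\UU(R)-G\ge0 ,
\]
the infimum being over densities on $\R^d$. The function $G$ is continuous. A dot will denote the derivative with respect to $\theta=\ln t=-\ln r$.

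\begin{lemma}\label{lem:G}
In the sense of distributions,
\begin{equation}\label{eq:G}
\dot G\ge-\frac K{c\alpha},\qquad c\big(\ddot G+(1-2\alpha)\dot G\big)\le2K-P .
\end{equation}
\end{lemma}

\begin{proof}
Let $r_2<r_1$ and $\lambda_j=\lambda(r_j)$. We use the triangle inequality together with
\[
\frac{(A+B)^2}{\lambda_1}\le\frac{A^2}{\lambda_2}+\frac{B^2}{\lambda_1-\lambda_2},
\]
and then \eqref{eq:BB} with the Cauchy--Schwarz inequality. This gives
\[
G(r_1)-G(r_2)\le\frac{W_2^2(R(r_1),R(r_2))}{2(\lambda_1-\lambda_2)}\le\frac1{c\alpha}\int_{r_2}^{r_1}K\,\frac{\mathrm dr}r ,
\]
which is the first inequality.

For the second one, define on $\T$
\[
w(r)=\min_\zeta\big\{\tfrac12W_2^2(\varrho(r),\zeta)+\lambda(r)\UU(\zeta)\big\}.
\]
Let $\eta$ and $T$ be given at $r_0$ by Lemma~\ref{lem:jko} with $q=\sigma$. Then $\Phi+\lambda\UU(\eta)$ touches $w$ from above at $r_0$. Apply Lemma~\ref{lem:virial} with $Y=\T$, and drop the Korteweg term thanks to \eqref{eq:sign}. The coefficient of $\UU(\eta)$ is $a+\lambda''$, which is nonnegative by \eqref{eq:c}, and $\UU(\eta)\le w/\lambda$. Hence
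\begin{equation}\label{eq:wL}
w''\le2\,\overline{aK}-a\,\UU(\bar R)+(a+\lambda'')\frac w\lambda+o_h .
\end{equation}

Let $G_h$ be defined like $G$, with $\bar R$ in place of $R$. We claim that $w/\lambda\to G_h$ as $L\to\infty$, pointwise and locally boundedly. Compactly supported $\zeta$ suffice to compute $G_h$. Periodization does not increase $W_2$, and for large $L$ it preserves $\UU(\zeta)$ for such $\zeta$. This gives the local bound and $\limsup w/\lambda\le G_h$. Conversely, $\zeta=T_\#\bar R(r_0)$ is a density on $\R^d$ whose periodization is $\eta$. So $\UU(\zeta)\le\UU(\eta)$ and $W_2^2(\bar R(r_0),\zeta)\le2\Phi(r_0)$, whence $G_h\le w/\lambda$. The claim follows.

Next, $|\sqrt{G_h}-\sqrt G|\le W_2(\bar R,R)/\sqrt{2\lambda}$ tends to $0$ locally uniformly as $h\to0$. Passing to the limit in \eqref{eq:wL} yields
\[
\lambda G''+2\lambda'G'\le a(2K-P).
\]
In the variable $\theta$, this is the second inequality.
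\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} for $\nu=0$]
Let $\beta$ be given by \eqref{eq:beta}, and set
\[
\mathcal L=F-G+c\beta\dot G=K+P+c\beta\dot G .
\]
By \eqref{eq:G}, $\mathcal L$ has locally bounded variation and $\mathcal L\ge P+(1-\beta/\alpha)K$. By \eqref{eq:mono}, $\dot F\le-(2-\alpha)K$. Using \eqref{eq:G} again,
\begin{equation}\label{eq:lyap}
\dot{\mathcal L}+\beta\mathcal L\le-(2-\alpha-3\beta)K-\big(1-c\beta(\beta+2\alpha-1)\big)\dot G .
\end{equation}

If $\alpha>1/2$, then $\beta=(2-\alpha)/3<\alpha$. Choose
\[
c=\frac9{(2-\alpha)(5\alpha-1)} .
\]
Condition \eqref{eq:c} reduces to $(2\alpha-1)(\alpha+1)\ge0$, and the right side of \eqref{eq:lyap} vanishes. So $\mathcal L\le Ce^{-\beta\theta}$ for $\theta\ge0$, and $K+P\le Ce^{-\beta\theta}$.

If $\alpha\le1/2$, then $\beta=\alpha$. Choose $c=1/(\alpha(1-\alpha))$, so that $\dot G\ge-(1-\alpha)K$. The right side of \eqref{eq:lyap} equals
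\[
-(2-4\alpha)\Big(K+\frac{\dot G}{1-\alpha}\Big)\le0 .
\]
So $P\le\mathcal L\le Ce^{-\alpha\theta}$. Moreover,
\[
\frac{\mathrm d}{\mathrm d\theta}(K+P)=\dot F-\dot G\le-K=-(K+P)+P .
\]
Since $\alpha<1$, we get $K+P\le Ce^{-\beta\theta}$ in this case too.

Now \eqref{ka} follows from \eqref{eq:BB}. As $F$ is nondecreasing in $r$, for every density $\mu$ we have
\[
\UU(R_\infty)\le F(r)\le G(r)+Cr^\beta\le\UU(\mu)+Cr^{-\alpha}W_2^2(R(r),\mu)+Cr^\beta .
\]
Together with \eqref{ka}, this gives \eqref{kc}, and \eqref{kb} for $\mu=R_\infty$.
\end{proof}

\subsection{The viscous case}
The viscous stress has no sign, so we need a potential with bounded Hessian. In the next two lemmas, $\omega\in C_c^\infty(0,\infty)$ is nonnegative.

For a continuous periodic function $k$, let
\[
Qk(y)=\min_{z\in\R^d}\big\{k(z)+\tfrac12|y-z|^2\big\}.
\]
Then $\phi=\frac12|y|^2-Qk$ is the Legendre transform of $k+\frac12|z|^2$. For a.e.\ $y$ the minimum is attained only at $T(y)=\nabla\phi(y)$. By dominated convergence, for continuous periodic $b$,
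\begin{equation}\label{eq:dQ}
\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\int_\T Q(k+sb)\,\varrho=\int_\T b(T)\,\varrho .
\end{equation}

\begin{lemma}\label{lem:robust}
Let $(R,\Lambda)$ solve \eqref{sys} with $\eps=0$ and any $\mathbb E\in L^1_{\rm loc}(0,\infty;L^1)$. For every density $\mu$,
\[
\int\omega a\big(\UU(R)-\UU(\mu)\big)\dd r\le\int\omega\big(\|\Lambda\|_2^2+C\|\mathbb E\|_1\big)\dd r+\frac12\int|\omega''|\,W_2^2(R,\mu)\dd r ,
\]
where $C$ depends only on $d$ and $\gamma$.
\end{lemma}

\begin{proof}
By approximation we may assume that $\mu\in L^\gamma$ has compact support. For large $L$ we view $\mu$ as a density on $\T$. Let $\ell=d+1/\sigma$, and let $\mathcal A$ be the set of periodic $k$ such that
\[
\chi_k:=k+\tfrac12(1-1/\ell)|z|^2
\]
is convex. This set is convex, closed and equi-Lipschitz, so we may define
\[
w(r)=\max_{k\in\mathcal A}\int_\T\big(Qk\,\varrho(r)-k\mu\big).
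\]
The function $w$ is continuous, and $0\le w\le\frac12W_2^2(\bar R,\mu)$.

Let $k$ be a maximizer at $r_0$, with associated $\phi$, $T$ and $g$, and write $\varrho=\varrho(r_0)$. Since $\phi^*=\chi_k+|z|^2/(2\ell)$, we have $0\le g\le\ell I$. By \eqref{eq:dQ},
\begin{equation}\label{eq:VI}
\int_\T(k'-k)(T)\,\varrho\le\int_\T(k'-k)\,\mu,\qquad\forall\,k'\in\mathcal A .
\end{equation}
We also have $Qk'(X)\le k'(T)+\frac12|X-T|^2$. These two facts show that $\Phi+\int(k(T)\varrho-k\mu)$ touches $w$ from above at $r_0$.

Let $Y$ be the set where $T$ is differentiable and $g<\ell I$. Almost everywhere outside $Y$ we have $\tr g\ge\ell$. We claim that $T_\#(\mathbf 1_Y\varrho)\le\mu$.

Let $b\ge0$ be smooth and periodic. For $s>0$, define $k_s$ by requiring $\chi_{k_s}$ to be the convex envelope of $\chi_k+sb$. Then $k_s\in\mathcal A$ and $k\le k_s\le k+sb$. Take $y\in Y$ and $z_0=T(y)$. There is $\ell'<\ell$ such that
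\[
\phi(y+\xi)\le\phi(y)+z_0\cdot\xi+\tfrac{\ell'}2|\xi|^2
\]
for small $\xi$. Hence, for $z$ near $z_0$,
\[
\phi^*(z)\ge\phi^*(z_0)+y\cdot(z-z_0)+\tfrac1{2\ell'}|z-z_0|^2 .
\]
By convexity, $\chi_k$ exceeds a supporting affine function at $z_0$ by a positive multiple of $\min(|z-z_0|^2,|z-z_0|)$, on all of $\R^d$. The first order Taylor remainder of $b$ at $z_0$ is bounded by a multiple of the same quantity. So $k_s(z_0)=k(z_0)+sb(z_0)$ for small $s$. Taking $k'=k_s$ in \eqref{eq:VI} and using Fatou's lemma, we get $\int_Yb(T)\varrho\le\int b\mu$. This proves the claim.

Lemma~\ref{lem:virial} with $\eta=\mu$ now gives
\[
w''\le\overline{\|\Lambda\|_2^2}+a\big(\UU(\mu)-\UU(\bar R)\big)+C\,\overline{\|\mathbb E\|_1}+o_h .
\]
Test this with $\omega$, use the bounds on $w$, and let $h\to0$.
\end{proof}

When $\eps>0$, we shall apply Lemma~\ref{lem:robust} to $R_\kappa=R*\Gamma_\kappa$. The next lemma controls the internal energy lost in this convolution.

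\begin{lemma}\label{lem:small}
Let $\eps>0$ and $\mathbb E=\nu\sqrt R\,\mathbb V$. For all constants $\kappa,\lambda>0$,
\[
\int\omega a\Big(\UU(R)-e^{\frac{\alpha\gamma\kappa^2}{2\lambda}}\,\UU(R_\kappa)\Big)\dd r\le\int\omega\Big(2aK+\frac{\lambda\nu^2}{3\eps^2}\|\mathbb V\|_2^2\Big)\dd r+\int|\omega'|\sqrt{2dM\lambda aK}\dd r .
\]
\end{lemma}

\begin{proof}
Let $w(r)=\min_\zeta\{\frac12W_2^2(\varrho(r),\zeta)+\lambda\int_\T\zeta\ln\zeta\}$. Let $\eta,T,k$ be given at $r_0$ by Lemma~\ref{lem:jko} with $q=0$. Up to a constant, $\Phi$ touches $w$ from above at $r_0$.

We have $|\mathbb E^\sharp|^2\le\nu^2\varrho\,(|\mathbb V|^2)^\sharp$. So \eqref{eq:sign} and Young's inequality give
\[
-\frac{\eps^2}4\int_\T\varrho\,g:\nabla^2V+\int_\T(I-g):\mathbb E^\sharp\le\frac{\lambda\nu^2}{3\eps^2}\,\overline{\|\mathbb V\|_2^2}.
\]
By \eqref{eq:EL}, the function $\lambda\ln\eta+\frac12|z|^2$ is convex. Jensen's inequality then yields $\eta^\sigma\le e^{\alpha\kappa^2/(2\lambda)}\,\eta^\sigma*\Gamma_\kappa$. Since $\eta\circ T\le\eta$,
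\[
\int_\T\eta^\gamma=\int_\T\varrho\,\eta(T)^\sigma\le\int_\T\varrho\,\eta^\sigma\le e^{\frac{\alpha\kappa^2}{2\lambda}}\int_\T(\varrho*\Gamma_\kappa)\,\eta^\sigma .
\]
By H\"older's inequality, $\UU(\eta)\le e^{\alpha\gamma\kappa^2/(2\lambda)}\UU(\varrho*\Gamma_\kappa)$. Thus Lemma~\ref{lem:virial} gives
\[
w''\le2\,\overline{aK}+a\Big(e^{\frac{\alpha\gamma\kappa^2}{2\lambda}}\UU(\varrho*\Gamma_\kappa)-\UU(\bar R)\Big)+\frac{\lambda\nu^2}{3\eps^2}\,\overline{\|\mathbb V\|_2^2}+o_h .
\]

In particular $w$ is locally Lipschitz, and $w'(r_0)=\Phi'(r_0)=\int\varrho v\cdot(y-T)$ for a.e.\ $r_0$. Since $\Delta k\ge-d$,
\[
\int_\T\varrho|y-T|^2=\int_\T\eta|\nabla k|^2=-\lambda\int_\T\eta\,\Delta k\le dM\lambda .
\]
So $|w'|^2\le2dM\lambda\,\overline{aK}$. Now test the inequality for $w''$ with $\omega$, and integrate by parts once.

As $L\to\infty$, the function $\varrho*\Gamma_\kappa$ stays bounded, and its distance to $\bar R*\Gamma_\kappa$ in $L^1([-L/2,L/2]^d)$ tends to $0$. So $\UU(\varrho*\Gamma_\kappa)\to\UU(\bar R*\Gamma_\kappa)$ boundedly. We conclude by letting $h\to0$.
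\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} for $\nu>0$]
Here $\alpha<1$. By \eqref{eq:mono}, the function
\[
D(r)=F(r)+\frac{\nu dM}{2(1-\alpha)}r^{1-\alpha}-\UU(R_\infty)
\]
is nondecreasing, after modification on a null set. It is nonnegative, and
\begin{equation}\label{eq:D}
\int_{r_1}^{r_2}K\,\frac{\mathrm dr}r\le D(r_2)-D(r_1),\qquad\int_0^1r^{2-\alpha}\|\mathbb V\|_2^2\dd r<\infty .
\end{equation}
Fix $0\le\omega_0\in C_c^\infty(1,2)$ with $\int\omega_0a=1$. For $s\le1/2$, put
\[
\omega(r)=s^{1-\alpha}\omega_0(r/s),\qquad\varkappa=s^{(1-\alpha)/3},\qquad I_s=\int_s^{2s}K\,\frac{\mathrm dr}r ,
\]
so that $\int\omega a=1$. We claim that, for every density $\mu$,
\begin{equation}\label{eq:avg}
\int\omega aF\dd r\le\UU(\mu)+CI_s+Cs^{-\alpha}\sup_{[s,2s]}W_2^2(R,\mu)+C\varkappa .
\end{equation}
Note that $\int\omega aK\le CI_s$. By \eqref{eq:D}, we also have
\[
\int\omega\|\mathbb V\|_2^2\dd r\le\frac Cs,\qquad\int\omega\|\mathbb V\|_2\dd r\le C\varkappa^{3/2}.
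\]
If $\eps=0$, the claim is therefore Lemma~\ref{lem:robust}.

If $\eps>0$, choose $\lambda=s\varkappa$ and $\kappa^2=s\varkappa^2$. Since $F$ is bounded, Lemma~\ref{lem:small} gives
\begin{equation}\label{eq:loss}
\int\omega a\big(\UU(R)-\UU(R_\kappa)\big)\dd r\le CI_s+C\varkappa .
\end{equation}
Let $\Lambda_\kappa=\big((\sqrt R\Lambda)*\Gamma_\kappa\big)/\sqrt{R_\kappa}$, so that $\|\Lambda_\kappa\|_2\le\|\Lambda\|_2$. The pair $(R_\kappa,\Lambda_\kappa)$ solves \eqref{sys} without the Korteweg term, and with the stress
\[
\mathbb E_\kappa=\Big(\Lambda\otimes\Lambda-\frac{\eps^2}2\mathbb K[R]+\nu\sqrt R\,\mathbb V\Big)*\Gamma_\kappa-\Lambda_\kappa\otimes\Lambda_\kappa+a\big(R^\gamma*\Gamma_\kappa-R_\kappa^\gamma\big)I .
\]
Since $R^\gamma*\Gamma_\kappa\ge R_\kappa^\gamma$,
\[
\|\mathbb E_\kappa\|_1\le C\Big(aK+\kappa^{-2}+\|\mathbb V\|_2+a\big(\UU(R)-\UU(R_\kappa)\big)\Big).
\]
Moreover $\kappa^{-2}\int\omega\le C\varkappa$ and $s^{-\alpha}W_2^2(R,R_\kappa)\le C\varkappa^5$. Thus Lemma~\ref{lem:robust} for $R_\kappa$, together with \eqref{eq:loss}, proves \eqref{eq:avg}.

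Let $0<m<1$, and split the integral in \eqref{eq:BB} at $ms$. By the Cauchy--Schwarz inequality and \eqref{eq:D},
\[
s^{-\alpha}\sup_{[s,2s]}W_2^2(R,R_\infty)\le C\big(D(2s)-D(ms)\big)+Cm^\alpha D(ms).
\]
So \eqref{eq:avg} with $\mu=R_\infty$ gives, with $C_1$ independent of $m$ and $s$,
\[
D(ms)\le\int\omega aD\dd r\le C_1\big(D(2s)-D(ms)\big)+C_1m^\alpha D(ms)+C_1\varkappa .
\]
Fix $m$ such that $C_1m^\alpha\le1/2$. Then
\[
D(ms)\le\frac{2C_1}{1+2C_1}D(2s)+s^{(1-\alpha)/3}.
\]
By iteration, $D(r)\le Cr^\beta$ for some $\beta\in(0,(1-\alpha)/3]$. This gives \eqref{kb}, and \eqref{ka} follows from \eqref{eq:BB} and \eqref{eq:D}. Finally, \eqref{kc} follows from \eqref{eq:avg}, because $F\ge\UU(R_\infty)-Cr^{1-\alpha}$.
\end{proof}

\section{Nonlinear Schr\"odinger equation}\label{sec:nls}

\subsection{A priori estimates}
We return to the variable $t$, and assume $\psi_0\ne0$. Let $\gamma=1+\sigma$, so that $\alpha=d\sigma$, and let $c_\sigma=(\sigma/\gamma)^{1/\sigma}$. The Madelung transform
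\[
\rho=c_\sigma|\psi|^2,\qquad\sqrt\rho\,u=\sqrt{c_\sigma}\,\operatorname{Im}\big(\bar\psi\nabla\psi/|\psi|\big),
\]
with the value $0$ where $\psi=0$, gives a weak solution of \eqref{f1}--\eqref{f2} with $\eps=1$ and $\nu=0$ \cite{AM}. It satisfies (A1)--(A3), with constant energy. Writing $n=|\Psi|^2$, we have
\[
R=c_\sigma n,\qquad2K=c_\sigma t^{\alpha-2}\|\nabla\Psi\|_2^2 .
\]
So the first assertion of Theorem~\ref{th:nls} is case (ii) of Theorem~\ref{th:main}.

Assume now $4/5<\alpha\le1$. Then $\gamma\le2$ and $\beta=(2-\alpha)/3$. Let $n_\infty=R_\infty/c_\sigma$. By \eqref{eq:rates}, \eqref{eq:pL1} and continuity in time,
\begin{equation}\label{eq:nlsest}
\|\nabla\Psi(t)\|_2^2\le Ct^{2-\alpha-\beta},\qquad\|n(t)^\gamma-n_\infty^\gamma\|_1\le Ct^{-\beta/2},\qquad\forall\,t\ge1 .
\end{equation}
The function $\Psi\in C([1,\infty);H^1)\cap C^1([1,\infty);H^{-1})$ solves
\[
i\partial_t\Psi+\frac1{2t^2}\Delta\Psi=t^{-\alpha}n^\sigma\Psi .
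\]

\subsection{Proof of modified scattering}
As in \cite{TY}, we pair $\Psi(t)$ with its value at an earlier time. Set
\[
\delta=\frac\beta2-(1-\alpha)=\frac{5\alpha-4}6>0 .
\]
Fix $t_0\ge1$ and let $t\in[t_0,2t_0]$. Write
\[
\Psi_0=\Psi(t_0),\qquad n_0=n(t_0),\qquad s(t)=S(t)-S(t_0)\le t_0^{1-\alpha}.
\]
Define $N\ge1$ by $N^\sigma=t_0^\delta$, and put
\[
\chi(t)=e^{-is(t)n_0^\sigma}\,\min\big(1,(2-n_0/N)_+\big)\,\Psi_0 .
\]
This is the image of $\Psi_0$ under a map of $\mathbb C$ with Lipschitz constant at most $C(1+sN^\sigma)$. So $\|\nabla\chi(t)\|_2\le CN^\sigma t_0^{1-\alpha}\|\nabla\Psi_0\|_2$. The cutoff has a small effect:
\begin{equation}\label{eq:cut}
\big\|\chi(t)-e^{-is(t)n_0^\sigma}\Psi_0\big\|_2^2\le\int_{n_0>N}n_0\le N^{-\sigma}\int n_0^\gamma\le Ct_0^{-\delta}.
\end{equation}
We have
\[
\frac{\mathrm d}{\mathrm dt}\int\Psi\bar\chi=-\frac i{2t^2}\int\nabla\Psi\cdot\nabla\bar\chi-\frac i{t^\alpha}\int(n^\sigma-n_0^\sigma)\Psi\bar\chi .
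\]
To bound the last term we use
\begin{equation}\label{eq:elem}
|p^\sigma-q^\sigma|\max(p,q)\le|p^\gamma-q^\gamma|,\qquad p,q\ge0 .
\end{equation}
Together with \eqref{eq:nlsest}, this gives
\[
\int_{t_0}^{2t_0}\Big|\frac{\mathrm d}{\mathrm dt}\int\Psi\bar\chi\Big|\dd t\le CN^\sigma t_0^{2-2\alpha-\beta}+Ct_0^{1-\alpha-\beta/2}\le Ct_0^{-\delta}.
\]
The $L^2$ norms of $\Psi(t)$ and $\chi(t)$ are constant. Expanding the square and using \eqref{eq:cut} at $t=t_0$, we get
\[
\|\Psi(t)-\chi(t)\|_2^2\le\|\Psi_0-\chi(t_0)\|_2^2+Ct_0^{-\delta}\le Ct_0^{-\delta}.
\]
Next, $|e^{ip}-e^{iq}|^2\le2|p-q|$ for real $p,q$. By \eqref{eq:elem} and \eqref{eq:nlsest},
\[
\big\|\big(e^{-isn_0^\sigma}-e^{-isn_\infty^\sigma}\big)\Psi_0\big\|_2^2\le2s\,\|n_0^\gamma-n_\infty^\gamma\|_1\le Ct_0^{-\delta}.
\]
Let $\Theta(t)=e^{iS(t)n_\infty^\sigma}\Psi(t)$. The last two bounds and \eqref{eq:cut} show that
\[
\|\Theta(t)-\Theta(t_0)\|_2\le Ct_0^{-\delta/2},\qquad t_0\le t\le2t_0 .
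\]
By dyadic summation, $\Theta(t)$ has a limit $\Psi_+$ in $L^2$, and $\|\Theta(t)-\Psi_+\|_2\le Ct^{-\delta/2}$. Since $|\Theta|^2=n\to n_\infty$ in $L^1$, we have $|\Psi_+|^2=n_\infty$. Theorem~\ref{th:nls} is proved.\qed

\section{Proof of Proposition~\ref{prop:opt}}\label{sec:opt}

\subsection{Euler and Euler--Korteweg}
Let $\mathcal I(r)=\frac12\int|y|^2R$. It extends continuously to $r=0$, because $R\to R_\infty$ in $W_2$. Testing \eqref{sys} with $|y|^2$ and $y$, as in Appendix~\ref{app:energy}, and using \eqref{eq:rates}, we find
\[
\mathcal I''=r^{\alpha-2}\big(2K+\alpha\,\UU(R)\big)=r^{\alpha-2}\big(\alpha\,\UU(R_\infty)+o(1)\big)\qquad\text{as }r\to0 .
\]
Since $\alpha<1$, two integrations give
\[
\mathcal I(0)-\mathcal I(r)\sim\frac{\UU(R_\infty)}{1-\alpha}\,r^\alpha,\qquad\text{with }\UU(R_\infty)>0 .
\]
On the other hand, $\big|\sqrt{2\mathcal I(r)}-\sqrt{2\mathcal I(0)}\big|\le W_2(R(r),R_\infty)$. This proves (a).

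\subsection{Navier--Stokes}
Let $\gamma=1+2/d$ and
\[
\rho=(1+t)^{-d/2}f\Big(\frac x{\sqrt{1+t}}\Big),\qquad u=\frac x{2(1+t)} .
\]
Equation \eqref{f1} holds for any $f$, and \eqref{f2} reduces to $\nabla(f^\gamma-\frac\nu2f)=\frac14\xi f$ in the variable $\xi=x/\sqrt{1+t}$. This is satisfied if
\[
\frac\gamma\sigma f^\sigma-\frac\nu2\ln f=\frac{|\xi|^2}8+c .
\]
As a function of $f$, the left side is a decreasing diffeomorphism from some interval $(0,f_*)$ onto a half-line $(c_*,\infty)$. So each $c>c_*$ defines a smooth positive $f$ with Gaussian decay. The resulting solution satisfies (A1)--(A3). It spreads like $\sqrt t$, so $R(t)$ converges weakly to $M\delta_0$. This proves (b).\qed

\appendix

\section{Computations of energy estimates}\label{app:energy}

Write \eqref{f2} as $\partial_tm+\Div\pi=0$, with $m=\rho u$. Define, at $x=ty$,
\[
J=t^d(x\rho-tm),\qquad\Pi=t^d\big(\rho\,x\otimes x-t\,x\otimes m-t\,m\otimes x+t^2\pi\big).
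\]
By the chain rule, which applies to distributions,
\[
t^2\partial_tR=\Div_yJ,\qquad t^2\partial_tJ=\Div_y\Pi .
\]
This is the projective invariance studied in \cite{Se21}. Since $\partial_r=-t^2\partial_t$, inserting the expression of $\pi$ gives \eqref{sys}.

By (A1) and (A2), we may test \eqref{f1} with $1$ and $|x|^2$, and \eqref{f2} with $x$. To do so, multiply these functions by a cutoff at radius $N$ and let $N\to\infty$. The mass is constant, and
\begin{gather*}
\frac{\mathrm d}{\mathrm dt}\,\frac12\int\rho|x|^2=\int m\cdot x,\\
\frac{\mathrm d}{\mathrm dt}\int m\cdot x=2E+(\alpha-2)\,\UU(\rho)-\nu\int\sqrt\rho\,\tr\mathbb S .
\end{gather*}
We have $\UU(R)=t^\alpha\UU(\rho)$ and
\[
t^{2-\alpha}F=t^2E-t\int m\cdot x+\frac12\int\rho|x|^2 .
\]
Differentiating this identity and using (A3), we obtain
\[
t\frac{\mathrm dF}{\mathrm dt}\le-(2-\alpha)K-\nu t^{\alpha+1}\|\mathbb S\|_2^2+\nu t^\alpha\sqrt{dM}\,\|\mathbb S\|_2 .
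\]
Young's inequality and $\|\mathbb V\|_2=t^2\|\mathbb S\|_2$ give \eqref{eq:mono}.

\section{End of the proof of Lemma~\ref{lem:jko}}\label{app:jko}

Let $e^*(p)=\sup_{s\ge0}\,(ps-\lambda e_q(s))$. This function is $C^1$, convex, nonnegative, nondecreasing, and superlinear at $+\infty$. We maximize
\[
\mathcal J(k)=\int_\T Qk\,\varrho-\int_\T e^*(k)
\]
over continuous periodic $k$. Replacing $k$ by $\max_y\{Qk(y)-\frac12|y-\cdot|^2\}$ lowers $k$ and leaves $Qk$ unchanged. So we may restrict to those $k$ for which $k+\frac12|z|^2$ is convex. These functions are equi-Lipschitz, and $\mathcal J(k)\to-\infty$ when their mean tends to $\pm\infty$. Hence there is a maximizer $k$.

By \eqref{eq:dQ}, the continuous function $\eta=(e^*)'(k)$ equals $T_\#\varrho$. For every density $\zeta$,
\[
\tfrac12W_2^2(\varrho,\zeta)+\lambda\int_\T e_q(\zeta)\ge\int_\T\big(Qk\,\varrho-k\zeta+\lambda e_q(\zeta)\big)\ge\mathcal J(k),
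\]
with equality for $\zeta=\eta$. Thus $\eta$ is a minimizer and $T$ is optimal.

Since $k(T(y))\le Qk(y)\le k(y)$, we have $\eta\circ T\le\eta$. So, up to a null set, $T$ maps the open set $B=\{\eta<\min\varrho\}$ into itself. This gives $\int_B\eta\ge\int_B\varrho$, which forces $B$ to be empty. Therefore $\eta$ is positive and Lipschitz, and $k=\lambda e_q'(\eta)$.

The convex function $\phi^*=k+\frac12|z|^2$ is the potential of the optimal map from $\eta$ to $\varrho$. We now use Caffarelli's regularity theorem \cite{Ca} in its periodic form \cite{CE}: if two densities on $\T$ are positive and of class $C^{j,\vartheta}$, with $j\ge0$ and $0<\vartheta<1$, then the potentials of the optimal maps between them are of class $C^{j+2,\vartheta}$. Since $\eta$ is a smooth function of $k$, induction on $j$ shows that $\eta$, $\phi$ and $\phi^*$ are smooth. Finally $T^{-1}=\nabla\phi^*=\mathrm{id}+\nabla k$.\qed

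\end{document}
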